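\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\e}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\cc}{\mathbf{c}}

\title{Graded $q$--traces, instanton sums and\\ the modular anomaly equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study Nekrasov's partition function of the $\mathcal N=2^*$ gauge theory with group $U(N)$, which is the graded $q$--trace of the Ext vertex operator in rank $N$. S--duality predicts that the coefficients of its expansion at large Coulomb parameters are quasi--modular forms, and that their dependence on $E_2$ is governed by a heat equation. We prove both predictions, which are due to Minahan, Nemeschansky and Warner and to Bill\`o et al., for every $N$, to all orders, and for arbitrary mass and equivariant parameters. The proof writes the blow--up formula as a $q$--trace over $N$ pairs of charged free fermions, extracts a constant term, and solves the resulting formal difference equation.
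\end{abstract}

\section{Introduction}

Let $N\geq 1$, and let $M(n)$ be the moduli space of rank $N$ torsion free sheaves on $\mathbb P^2$ with $c_2=n$, framed along a line. This smooth variety carries the action of a torus $\mathbb T$ with finitely many fixed points. The equivariant parameters are $\e_1,\e_2$ for the plane and $a=(a_1,\dots,a_N)$ for the framing. The partition function of the $\mathcal N=2^*$ theory with mass $m$ is the series \cite{N}
\begin{equation}\label{Z}
Z=\sum_{n\geq0}q^n\sum_{p\in M(n)^{\mathbb T}}\ \prod_{w}\frac{w-m}{w},
\end{equation}
where $w$ runs over the tangent weights at $p$. It is the graded $q$--trace of the rank $N$ version of the Ext operator of \cite{CO}. An explicit formula is recalled in (\ref{Zsum}).

Put $\e=\e_1+\e_2$, $a_{ij}=a_j-a_i$, $(q)_\infty=\prod_{n\geq1}(1-q^n)$ and
\begin{equation}\label{kappa}
\kappa(s)=\frac{\sinh(ms/2)\,\sinh((\e-m)s/2)}{\sinh(\e_1s/2)\,\sinh(\e_2s/2)}=\sum_{n\geq0}\kappa_ns^n,
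\qquad \kappa_0=\frac{m(\e-m)}{\e_1\e_2}.
\end{equation}
For $N=1$ the trace equals $Z_1=(q)_\infty^{\kappa_0-1}$ \cite{NO}, \cite{CO}. In general $Z$ tends to $Z_1^N$ when all $a_{ij}\to\infty$, and one considers the expansion
\begin{equation}\label{F}
F=\sum_{i<j}\kappa(\partial_x)\log x\Big|_{x=a_{ij}}+\log\frac{Z}{Z_1^N}=\sum_{n\geq0}F_n .
\end{equation}
Here $F_0=\kappa_0\sum_{i<j}\log a_{ij}$, and $F_n$ is homogeneous of degree $-n$ in $a$ for $n\geq1$. The first sum in (\ref{F}) is the zeta--regularized one--loop term. It does not involve $q$.

The S--duality conjecture for this expansion has two parts. First, each $F_n$ should be a quasi--modular form of weight $n$ for $SL(2,\Z)$. Second, $F$ should satisfy the {\em modular anomaly equation}
\begin{equation}\label{anom}
\frac{\partial}{\partial E_2}\,e^{F}=\frac{\e_1\e_2}{24}\,\Delta_a\,e^{F},\qquad \Delta_a=\sum_{i=1}^N\partial_{a_i}^2 .
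\end{equation}
Our main results, Theorems \ref{main1} and \ref{main2}, establish both parts.

These properties were found by Minahan, Nemeschansky and Warner \cite{MNW} in the limit $\e_1,\e_2\to0$, starting from the Seiberg--Witten curve. The version with $\e_1,\e_2$ was developed for $N=2$ in \cite{HKK}, \cite{B1}, and was approached through null vector equations in \cite{KT}. For general $N$ it was formulated by Bill\`o et al.\ \cite{B2}, \cite{B3}, who derived it from the hypothesis of S--duality and tested it at low orders.

The closest theorems that we know concern rank one. Each $F_n$ is a polynomial in rank one averages of tautological classes (see (\ref{factor})). When $\e=0$ such averages are quasi--modular, by Carlsson's extension \cite{C} of the Bloch--Okounkov theorem \cite{BO}; for surfaces with numerically trivial canonical class see \cite{ACCX}, and also \cite{HM}. When $\e\neq0$ the averages involve multiple $q$--zeta values that are not quasi--modular \cite{O}, \cite{Mo}. The conjecture asserts, among other things, that all of these cancel in $F$.

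A heat equation for the five--dimensional theory was obtained in \cite{HIKLV} from the refined topological vertex. Its comparison with instanton sums rests on a change of preferred direction, which was studied rigorously in \cite{FOS}. A degeneration of those results may well lead to another proof of the conjecture. We are not aware of one in the literature, and we do not use them.

The fermionic $q$--trace of Section 2 is adapted from Milas' treatment of the Bloch--Okounkov functions \cite{Mi}. There one takes a fermionic $q$--trace over all charges, keeps track of the charge with a control variable, and extracts a constant term. An exponential substitution turns such traces into Laurent series whose coefficients are built from Eisenstein series. The unknown trace is then determined by a formal difference equation together with a symmetry. Our argument resembles this last step, except that our difference equation comes from the blow--up formula of Kuhn, Leigh and Tanaka \cite{KLT} rather than from the cyclicity of the trace.

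The use of blow--up formulas as recursions goes back to Nakajima and Yoshioka \cite{NY}. Their compatibility with modular anomalies was observed in \cite{GHKSW}, \cite{S}. In \cite{AKL} the formula of \cite{KLT} is combined with a symmetry in order to constrain Vafa--Witten invariants.

The paper is arranged as follows.
\begin{itemize}
\item[(i)] Section 2 constructs, from a fermionic $q$--trace, a linear functional with values in quasi--modular forms of level one.
\item[(ii)] Section 3 collects the formal properties of $F$ and proves the conjecture at the single point $(\e_1,\e_2,m)=(1,-1,2)$.
\item[(iii)] Section 4 derives the difference equation and proves the main theorems.
\item[(iv)] Section 5 gives the transformation law under $SL(2,\Z)$ and an analytic interpretation of (\ref{F}).
\item[(v)] Appendix A contains the uniqueness lemma for the difference equation. Appendix B gives a second proof of the blow--up formula in the form that we need.
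\end{itemize}
{\em n.b.} As in the conjecture, our statements concern the expansion at $a=\infty$, and exponentially small corrections are not considered. The papers \cite{B3} and its sequel also make predictions for other gauge groups, which we do not treat.

\section{Correlation functions}

Let $\QM=\Q[E_2,E_4,E_6]=\bigoplus_n\QM_n\subset\Q[[q]]$ be the ring of quasi--modular forms, graded by weight \cite{KZ}. Thus $\QM_n=0$ if $n$ is odd or negative. The three generators are algebraically independent, and we write $\D=\partial/\partial E_2$.

\subsection{Charged free fermions}

Let $\mathcal F$ be the Fock space of a pair of charged fermions $\psi,\psi^*$. Let $J$ be the charge operator and put $H=L(0)+J/2$. Set
$$\vartheta(y)=(e^{y/2}-e^{-y/2})\prod_{n\geq1}\frac{(1-q^ne^y)(1-q^ne^{-y})}{(1-q^n)^2}.$$
Its reciprocal is the normalized charge zero trace of the iterate $X(Y[\psi,y]\psi^*,x)$ \cite{BO}, \cite{Mi}. Computing in the bosonic and in the fermionic basis gives the triple product identity
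\begin{equation}\label{triple}
{\rm tr}|_{\mathcal F}\,(-1)^Je^{y(J+1/2)}q^H=\frac1{(q)_\infty}\sum_{r\in\Z}(-1)^rq^{r(r+1)/2}e^{(r+1/2)y}=(q)_\infty^2\,\vartheta(y).
\end{equation}
As a formal series in $y$,
$$\vartheta(y)=y\exp\Big(-\sum_{j\geq1}\Big(\zeta(1-2j)+2\sum_{n\geq1}\sigma_{2j-1}(n)q^n\Big)\frac{y^{2j}}{(2j)!}\Big).$$
The inner bracket is $-E_2/12$ for $j=1$, and a modular form of weight $2j$ for $j\geq2$. Therefore
\begin{equation}\label{theta}
{\rm Coeff}_{y^{n+1}}\,\vartheta(y)\in\QM_n,\qquad \D\vartheta(y)=\frac{y^2}{24}\,\vartheta(y).
\end{equation}

Now consider $\mathcal F^{\otimes N}$, with charges $J_1,\dots,J_N$. The letters $J$ and $H$ will denote sums over the $N$ factors. For $k=(k_1,\dots,k_N)$ write $|k|=\sum k_i$, $k^2=\sum k_i^2$ and $\Delta_k=\sum\partial_{k_i}^2$. Let $V$ be a $\Q$--vector space, and let $P(k)$ be a polynomial with coefficients in $V[[q]]$. We define
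\begin{equation}\label{corr}
\langle P\rangle_z=(q)_\infty^{-2N}\,{\rm tr}|_{\mathcal F^{\otimes N}}\,(-1)^J\,P\big(J_1+\tfrac12,\dots,J_N+\tfrac12\big)\,e^{z(J+N/2)}q^H\ \in V[[q,z]].
\end{equation}

\begin{lemma}\label{lcorr}
\begin{itemize}
\item[(a)] If $P$ is a monomial of degree $r$, then ${\rm Coeff}_{z^j}\langle P\rangle_z\in\QM_{j+r-N}$.
\item[(b)] If $P$ has coefficients in $V\otimes\QM$, then
$$\D\langle P\rangle_z=\Big\langle \D P+\frac1{24}\sum_i(z+\partial_{k_i})^2P\Big\rangle_z .$$
\end{itemize}
\end{lemma}
\pf By (\ref{triple}), $\langle e^{\sum k_iy_i}\rangle_z=\prod_i\vartheta(z+y_i)$. Comparing Taylor coefficients in the $y_i$, we get
$$\langle P\rangle_z=\prod_i\vartheta(z+\partial_{k_i})\,P\,\Big|_{k=0}.$$
Both parts now follow from (\ref{theta}). \epf

\subsection{The constant term}

The series $\langle1\rangle_z=\vartheta(z)^N=z^N(1+\cdots)$ is invertible as a Laurent series in $z$. Define
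\begin{equation}\label{Lambda}
\Lambda(P)={\rm Coeff}_{z^0}\ \frac{\langle P\rangle_z}{\langle1\rangle_z}.
\end{equation}
This map is $\Q[[q]]$--linear, and $\Lambda(P)=P$ if $P$ does not depend on $k$. We call $P$ {\em balanced} if $\sum_i\partial_{k_i}P=0$.

\begin{proposition}\label{pLambda}
\begin{itemize}
\item[(a)] $\Lambda$ sends monomials of degree $r$ to $\QM_r$.
\item[(b)] If $P$ is balanced and has coefficients in $V\otimes\QM$, then
$$\D\Lambda(P)=\Lambda\big(\D P+\tfrac1{24}\Delta_kP\big).$$
\item[(c)] If $P$ is balanced and $\sum_{k\in\Z^N,\,|k|=d}q^{k^2/2}P(k)=0$ for every $d\in\Z$, then $\Lambda(P)=0$.
\end{itemize}
\end{proposition}
\pf The coefficient of $z^{-j}$ in $\vartheta(z)^{-N}$ lies in $\QM_{N-j}$, so (a) follows from Lemma \ref{lcorr}(a).

For (b), expand $\sum_i(z+\partial_{k_i})^2=Nz^2+2z\sum_i\partial_{k_i}+\Delta_k$ in Lemma \ref{lcorr}(b). The first term cancels against the derivative of the denominator in (\ref{Lambda}). The second term annihilates $P$.

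For (c), decompose (\ref{corr}) according to the total charge. The shift by $\frac12$ does not change a balanced polynomial, so
$$\langle P\rangle_z=(q)_\infty^{-3N}\sum_{d\in\Z}(-1)^dq^{d/2}e^{z(d+N/2)}\sum_{k\in\Z^N,\,|k|=d}q^{k^2/2}P(k)=0.$$
\epf

\section{$q$--traces in rank $N$}

\subsection{The instanton sum}

Put $t_1=e^{\e_1}$, $t_2=e^{\e_2}$. For a finite character $W=\sum_we^w$ we write
$$\cc(W)=\prod_w\frac{w-m}{w},\qquad W^*=\sum_we^{-w},\qquad W(s)=\sum_we^{sw}.$$
The last two operations extend to ratios of virtual characters. For partitions $\lambda,\mu$ let
$$\gamma=\frac1{(1-t_1^{-1})(1-t_2^{-1})},\qquad D_\lambda=1-\gamma^{-1}\sum_{(i,j)\in\lambda}t_1^{1-i}t_2^{1-j},\qquad E_{\lambda\mu}=\gamma\,(1-D_\lambda^*D_\mu).$$
We recall from \cite[Section 2]{NY} that
\begin{equation}\label{armleg}
E_{\lambda\mu}=\sum_{(i,j)\in\lambda}t_1^{\,i-\mu^t_j}\,t_2^{\,\lambda_i-j+1}+\sum_{(i,j)\in\mu}t_1^{\,\lambda^t_j-i+1}\,t_2^{\,j-\mu_i},
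\end{equation}
where $\lambda^t$ is the transpose of $\lambda$, and that (\ref{Z}) is the following sum over $N$--tuples of partitions:
\begin{equation}\label{Zsum}
Z=\sum_{\lambda^1,\dots,\lambda^N}q^{\sum|\lambda^i|}\prod_{i,j=1}^N\cc\big(e^{a_{ij}}E_{\lambda^i\lambda^j}\big).
\end{equation}
By (\ref{armleg}) the weights in each term come in pairs $w$, $\e-w$. Such a pair contributes
\begin{equation}\label{pair}
\frac{(w-m)(w-\e+m)}{w(w-\e)}=1+\frac{m(\e-m)}{w(w-\e)}.
\end{equation}

\subsection{Expansion conventions}

Let $R_n$ be the $\Q$--span of the products of $n$ factors $a_{ij}^{-1}$, $i\neq j$. It is finite--dimensional, and $\partial_{a_i}R_n\subset R_{n+1}$. We always expand $(a_{ij}+w_0)^{-1}$ in nonnegative powers of $w_0$. Terms with coefficients in $R_n$ are said to have {\em order} $n$. The order zero part of $Z$ is $Z_1^N$, so (\ref{F}) is well defined.

Taylor's formula gives, for a finite character $W$ in $t_1,t_2$,
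\begin{equation}\label{taylor}
\log\cc(e^{\pm x}W)=W(\pm\partial_x)\,(e^{\mp m\partial_x}-1)\log x .
\end{equation}
Since $\gamma(-s)=e^{-\e s}\gamma(s)$, we also have
\begin{equation}\label{gk}
\gamma(s)(1-e^{-ms})+\gamma(-s)(1-e^{ms})=\kappa(s).
\end{equation}
Hence the factors $(i,j)$ and $(j,i)$ in (\ref{Zsum}) together have the logarithm
$$\kappa(\partial_x)\,(D^*_{\lambda^i}D_{\lambda^j}-1)(\partial_x)\log x\,\big|_{x=a_{ij}}.$$
The one--loop term removes the $-1$, and therefore
\begin{equation}\label{factor}
e^F=Z_1^{-N}\sum_{\lambda^1,\dots,\lambda^N}\ \prod_iq^{|\lambda^i|}\cc(E_{\lambda^i\lambda^i})\prod_{i<j}\exp\Big(\kappa(\partial_x)\,(D^*_{\lambda^i}D_{\lambda^j})(\partial_x)\log x\Big)\Big|_{x=a_{ij}}.
\end{equation}
Here and below $e^{F_0}=\prod_{i<j}a_{ij}^{\kappa_0}$ is a formal factor, which is differentiated by the usual rule.

Let $\cS_n$ be the space of all $f\in\Q(\e_1,\e_2)[m]$ that are homogeneous of degree $n$ in $(\e_1,\e_2,m)$ and satisfy
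\begin{equation}\label{sym}
f(\e_1,\e_2,m)=f(\e_2,\e_1,m)=f(\e_1,\e_2,\e-m),\qquad f(\e_1,\e_2,0)=0.
\end{equation}
Let $\cS_n^\circ\subset\cS_n$ be the finite--dimensional subspace on which $\e_1\e_2f$ is a polynomial. For example, $\kappa_n\in\cS_n^\circ$.

\begin{lemma}\label{lsym}
For $n\geq1$ we have $F_n\in(R_n\otimes\cS_n)[[q]]$. The coefficients of $F_n$ are regular at $(\e_1,\e_2)=(1,-1)$.
\end{lemma}
\pf This is clear for the one--loop term. Each term of (\ref{Zsum}) is a polynomial in $m$ and is homogeneous of degree zero in $(a,\e_1,\e_2,m)$. Transposing all the partitions exchanges $\e_1$ and $\e_2$, and (\ref{pair}) is invariant under $m\mapsto\e-m$. At $m=0$ we have $Z=Z_1^N$. Finally, the only denominators in $\e_1,\e_2$ are weights of the characters $E_{\lambda\lambda}$. At $(1,-1)$ these become $\pm h$, where $h$ is a hook length of $\lambda$. \epf

\subsection{The free fermion point}

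We write $f^\natural=f(1,-1,2)$ for the value at $\e_1=1$, $\e_2=-1$, $m=2$. The simplification of (\ref{Zsum}) at integral masses is familiar in rank one \cite{NO} and in rank two \cite{BM}. Let
$$\mathsf V(a,k)=\prod_i2k_i\ \prod_{i<j}\ \prod_{\pm,\pm}(a_{ij}\pm k_i\pm k_j).$$
This is the Vandermonde determinant in the $2N$ variables $a_i\pm k_i$.

\begin{proposition}\label{pfree}
We have $(e^F)^\natural=2^{-N}\langle\mathsf V\rangle_0$. Consequently $F_n^\natural\in R_n\otimes\QM_n$ for $n\geq1$, and (\ref{anom}) holds at the point $(1,-1,2)$.
\end{proposition}
\pf At this point $\cc(E_{\lambda\lambda})=\prod_h(1-4/h^2)$, the product being over the hook lengths of $\lambda$. It vanishes unless $\lambda$ is a staircase $(r,r-1,\dots,1)$ with $r\geq0$. Passing from $r-1$ to $r$ adds the hook lengths $1,3,\dots,2r-1$, which multiplies the product by $-(2r+1)/(2r-1)$. So the staircase has
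$$q^{|\lambda|}\,\cc(E_{\lambda\lambda})=(-1)^r(2r+1)\,q^{r(r+1)/2}.$$
With $t=t_1=t_2^{-1}$, it also has
$$D_\lambda=t^r-t^{r-1}+\cdots+t^{-r}=\frac{t^{r+1/2}+t^{-r-1/2}}{t^{1/2}+t^{-1/2}}.$$
Moreover,
\begin{equation}\label{knat}
\kappa^\natural(s)=(e^{s/2}+e^{-s/2})^2,\qquad Z_1^\natural=(q)_\infty^3 .
\end{equation}
Put $k_i=r_i+\frac12$. The factor indexed by $i<j$ in (\ref{factor}) is then $\prod_{\pm,\pm}(a_{ij}\pm k_i\pm k_j)$, so that
$$(e^F)^\natural=(q)_\infty^{-3N}\sum_{r_1,\dots,r_N\geq0}(-1)^{\sum r_i}\,q^{\sum r_i(r_i+1)/2}\,\mathsf V(a,k).$$
As $\mathsf V$ is odd in each $k_i$, the summand is invariant under $r_i\mapsto-1-r_i$. Extending the sum to $\Z^N$ proves the first assertion.

The polynomial $\mathsf V$ is homogeneous of degree $N+2N(N-1)$, and $(e^{F_0})^\natural=\prod_{i<j} a_{ij}^4$ has degree $2N(N-1)$. The order $n$ part of $(e^{F-F_0})^\natural$ thus comes from the monomials of degree $N+n$ in $k$. By Lemma \ref{lcorr}(a) it has weight $n$, and this property passes to the logarithm.

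Finally, a Vandermonde determinant is harmonic, so $\Delta_k\mathsf V=-\Delta_a\mathsf V$. Lemma \ref{lcorr}(b) gives $\D\langle\mathsf V\rangle_0=-\frac1{24}\Delta_a\langle\mathsf V\rangle_0$. This is (\ref{anom}) with $\e_1\e_2=-1$. \epf

\section{Difference equations}

For a function $f$ of $(\e_1,\e_2,m)$ we put
$$f^{(1)}=f(\e_1,\e_2-\e_1,m),\qquad f^{(2)}=f(\e_1-\e_2,\e_2,m),\qquad \delta f=f-f^{(1)}-f^{(2)}.$$

\subsection{The blow--up formula}

For $r\in\Z$ let
\begin{equation}\label{L}
L_r=\gamma-t_1^r\gamma^{(1)}-t_2^r\gamma^{(2)}.
\end{equation}
This is a finite character. It equals $\sum_{i+j\leq r-2}t_1^{i+1}t_2^{j+1}$ for $r\geq0$, and $\sum_{i+j\leq-r-1}t_1^{-i}t_2^{-j}$ for $r<0$, where $i,j\geq0$. In particular $L_0=0$, and (\ref{gk}) gives
\begin{equation}\label{dk}
\delta\kappa_n=0\qquad(n\geq0).
\end{equation}

Consider framed sheaves on the blow--up of $\mathbb P^2$ at the origin whose first Chern class is $d$ times the exceptional curve. By the description of the fixed points in \cite[Section 3]{NY}, the analogue of (\ref{Z}) for these sheaves is, up to an overall power of $q$,
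$$\widehat Z_d=\sum_{k\in\Z^N,\,|k|=d}q^{k^2/2}\,\ell_k\,Z^{(1)}(a+\e_1k)\,Z^{(2)}(a+\e_2k),\qquad \ell_k=\prod_{i\neq j}\cc\big(e^{a_{ij}}L_{k_j-k_i}\big).$$

\begin{theorem}[\cite{KLT}]\label{blow}
For every $d\in\Z$,
$$\widehat Z_d=Z\cdot(q)_\infty^{-N}\sum_{k\in\Z^N,\,|k|=d}q^{k^2/2}.$$
\end{theorem}

In \cite{KLT} this is proved for equivariant $\chi_{-y}$--genera, where a weight $w$ contributes $(1-ye^{-w})/(1-e^{-w})$. The ratio of the two generating series is shown there to be an explicit series in $q$ and $y$ alone. To obtain the form above, put $y=e^{\beta m}$, multiply all weights by $\beta$, and let $\beta\to0$. The ratio then depends only on $q$, and its value can be read off at $m=0$. It is enough to consider $0\leq d<N$, because $k\mapsto k+(1,\dots,1)$ multiplies both sides by the same power of $q$. Another proof is given in Appendix B.

Let
$$G(k)=F^{(1)}(a+\e_1k)+F^{(2)}(a+\e_2k)-F(a).$$
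By (\ref{dk}) the order zero part of $G$ vanishes. Its order $n$ part is the balanced polynomial
\begin{equation}\label{Gn}
G_n=-\delta F_n+\sum_{r=1}^n\frac1{r!}\Big(\sum_ik_i\partial_{a_i}\Big)^r\big(\e_1^rF^{(1)}_{n-r}+\e_2^rF^{(2)}_{n-r}\big).
\end{equation}

\begin{proposition}\label{pdiff}
$\Lambda(e^G)=1$, where $\Lambda$ is applied in each order.
\end{proposition}
\pf Fix $i<j$, and put $x=a_{ij}$, $r=k_j-k_i$. By (\ref{taylor}), (\ref{gk}) and (\ref{L}), the factors $(i,j)$ and $(j,i)$ contribute
$$\big(e^{r\e_1\partial_x}\kappa^{(1)}(\partial_x)+e^{r\e_2\partial_x}\kappa^{(2)}(\partial_x)-\kappa(\partial_x)\big)\log x$$
to $\log\ell_k$. Thus $\log\ell_k$ is exactly the contribution of the one--loop term to $G(k)$. Also $Z_1^{(1)}Z_1^{(2)}=Z_1/(q)_\infty$, since $\delta\kappa_0=0$. Dividing the identity of Theorem \ref{blow} by $Z\,(q)_\infty^{-N}$, we obtain
$$\sum_{k\in\Z^N,\,|k|=d}q^{k^2/2}\big(e^{G(k)}-1\big)=0\qquad(d\in\Z).$$
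Now apply Proposition \ref{pLambda}(c) in each order. \epf

This equation expresses $\delta F_n$ in terms of $F_0,\dots,F_{n-1}$. It has level one coefficients because all the charges $d$ were used at once. A single value of $d$ would introduce a lattice theta series as a denominator.

\subsection{Quasi--modularity}

\begin{theorem}\label{main1}
For all $N\geq1$ and $n\geq1$,
$$F_n\in R_n\otimes\cS_n^\circ\otimes\QM_n .$$
In particular, $\e_1\e_2F_n$ is a polynomial in $\e_1,\e_2,m$ and the $a_{ij}^{-1}$, and its coefficients are quasi--modular forms of weight $n$.
\end{theorem}
\pf Let $\mathcal P_n$ be the space of polynomials in $k$ in which the coefficient of every monomial of degree $r$ lies in $R_n\otimes\Q[\e_1,\e_2,m]\otimes\QM_{n-r}$. Then $\mathcal P_i\mathcal P_j\subset\mathcal P_{i+j}$. By Proposition \ref{pLambda}(a),
$$\Lambda(\mathcal P_n)\subset R_n\otimes\Q[\e_1,\e_2,m]\otimes\QM_n .$$

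Suppose that the theorem holds for $F_1,\dots,F_{n-1}$. The derivatives of $F_0$ of order $r\geq1$ lie in $R_r\otimes\cS_0^\circ$. Hence (\ref{Gn}) and Lemma \ref{A1} show that
$$G_j\in\mathcal P_j\quad(j<n),\qquad G_n+\delta F_n\in\mathcal P_n .$$
The order $n$ part of $e^G$ therefore lies in $-\delta F_n+\mathcal P_n$. By Proposition \ref{pdiff} it is annihilated by $\Lambda$, so
\begin{equation}\label{dF}
\delta F_n\in R_n\otimes\Q[\e_1,\e_2,m]\otimes\QM_n .
\end{equation}

Expand $F_n$ in a basis of $R_n$ and in powers of $q$. Each coefficient lies in $\cS_n$ by Lemma \ref{lsym}, and hence in $\cS_n^\circ$ by (\ref{dF}) and Lemma \ref{A2}. Thus $F_n\in R_n\otimes\cS_n^\circ\otimes\Q[[q]]$.

By Lemma \ref{A3}, the map $f\mapsto(\delta f,f^\natural)$ on $\cS_n^\circ$ has a $\Q$--linear left inverse. This inverse recovers $F_n$ from $\delta F_n$ and $F_n^\natural$, and it does not act on $q$. Both $\delta F_n$ and $F_n^\natural$ have coefficients in $\QM_n$, by (\ref{dF}) and Proposition \ref{pfree}. So does $F_n$. \epf

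\subsection{The modular anomaly equation}

By Theorem \ref{main1} we may now apply $\D$ to $F$.

\begin{theorem}\label{main2}
Equation (\ref{anom}) holds for every $N\geq1$.
\end{theorem}
\pf We have to show that
$$U=e^{-F}\Big(\D-\frac{\e_1\e_2}{24}\Delta_a\Big)e^F=\D F-\frac{\e_1\e_2}{24}\Big(\Delta_aF+\sum_i(\partial_{a_i}F)^2\Big)$$
vanishes. By Theorem \ref{main1}, $U=\sum_{n\geq2}U_n$ with $U_n\in R_n\otimes\cS_n^\circ\otimes\QM_{n-2}$. By Proposition \ref{pfree}, $U_n^\natural=0$.

Put
$$P=e^{F^{(1)}(a+\e_1k)}\,e^{F^{(2)}(a+\e_2k)}=e^Fe^G,$$
so that $\Lambda(P)=e^F$. Let $\nabla_1$ and $\nabla_2$ be the gradients acting on the first and on the second factor of $P$. On $P$ we have
$$\Delta_k-\e_1\e_2\Delta_a=(\e_1\nabla_1+\e_2\nabla_2)^2-\e_1\e_2(\nabla_1+\nabla_2)^2=-(\e_1\e_2)^{(1)}\nabla_1^2-(\e_1\e_2)^{(2)}\nabla_2^2,$$
because the mixed terms cancel. Proposition \ref{pLambda}(b) now gives
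\begin{align*}
e^FU&=\Lambda\Big(\D P+\frac1{24}\big(\Delta_k-\e_1\e_2\Delta_a\big)P\Big)\\
&=e^F\,\Lambda\Big(e^G\big(U^{(1)}(a+\e_1k)+U^{(2)}(a+\e_2k)\big)\Big).
\end{align*}
Suppose that $U_n$ is the first nonzero term of $U$. Cancel $e^F$ and take the order $n$ part of this identity. Since $e^G=1$ in order zero, we get $U_n=U_n^{(1)}+U_n^{(2)}$. Thus $\delta U_n=0$ and $U_n^\natural=0$. Lemma \ref{A3} forces $U_n=0$, a contradiction. \epf

\begin{remark}
{\em The constant term in $q$ of $F_n$ is $-(n-1)!\,\kappa_n\sum_{i<j}a_{ij}^{-n}$. So Theorem \ref{main1} gives
$$F_2=-\kappa_2E_2\sum_{i<j}a_{ij}^{-2},\qquad \kappa_2=\frac{\kappa_0(m-\e_1)(m-\e_2)}{12}.$$
For $N=2$, Theorem \ref{main2} then gives
$$F_4=\Big(\frac{\e_1\e_2\,\kappa_2(2\kappa_0-3)}{12}\,(E_2^2-E_4)-6\kappa_4E_4\Big)a_{12}^{-4}.$$
Both formulas agree with $Z/Z_1^2=1+24\kappa_2\,q/(a_{12}^2-\e^2)+O(q^2)$, which is immediate from (\ref{Zsum}). In general the anomaly equation and the constant term determine $F_n$ only up to a cusp form. The recursion in the proof of Theorem \ref{main1} determines it completely.}
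\end{remark}

\section{Relation with S--duality}

\subsection{Modular transformations}

Let $q=e^{2\pi i\tau}$ and $\Psi(a,\tau)=\exp\sum_{n\geq1}F_n$. By Theorem \ref{main1}, each order of $\Psi$ is holomorphic on the upper half--plane.

\begin{corollary}
\begin{itemize}
\item[(a)] For $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in SL(2,\Z)$ we have, in every order,
$$e^{F_0(a)}\,\Psi\Big((C\tau+D)a,\frac{A\tau+B}{C\tau+D}\Big)=\exp\Big(\frac{C\,\e_1\e_2}{4\pi i(C\tau+D)}\Delta_a\Big)\Big(e^{F_0(a)}\,\Psi(a,\tau)\Big).$$
\item[(b)] The series $f=-\e_1\e_2F$ can be specialized to $\e_2=0$, and further to $\e_1=\e_2=0$. In both cases it satisfies the equation of \cite{MNW},
$$\D f=-\frac1{24}\sum_i(\partial_{a_i}f)^2 .$$
\end{itemize}
\end{corollary}
\pf The term $F_n$ has weight $n$ and degree $-n$ in $a$. So the substitution in (a) amounts to adding $12C/(2\pi i(C\tau+D))$ to $E_2$. Now use Taylor's formula in $E_2$ together with (\ref{anom}). Part (b) follows from the polynomiality in Theorem \ref{main1} and from the identity $\e_1\e_2U=0$. \epf

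Multiply $e^F$ by the classical factor $\exp(-\pi i\tau\sum a_i^2/\e_1\e_2)$. Part (a) then says that, up to a factor independent of $a$, the transformation $\tau\mapsto-1/\tau$ acts by the stationary phase expansion of the Fourier transform with kernel $\exp(2\pi i\sum a_ia_i'/\e_1\e_2)$. For $N=2$ this form of the conjecture goes back to \cite{GMM}, \cite{Ne}, \cite{B1}.

\begin{remark}
{\em For $N=2$, the series $Z/(Z_1^2\,(q)_\infty)$ is the normalized one--point Virasoro block on the torus \cite{FL}. The central charge is $1+6\e^2/\e_1\e_2$, the external weight is $\kappa_0$, and the internal weight is $(\e^2-a_{12}^2)/4\e_1\e_2$. Our theorems thus describe the expansion of this $q$--trace at large internal weight.}
\end{remark}

\subsection{Complex variables}

So far the expansion in $a$ was taken separately for each power of $q$. We record a range of parameters in which it is an asymptotic expansion of the summed series. For the convergence of instanton sums in general see \cite{FM}.

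\begin{proposition}
Let $\e_1>0>\e_2$, $m\in\mathbb C$ and $|q|<1$. Let $a=ib/u$, where $b\in\mathbb R^N$ has distinct entries. Then (\ref{Zsum}) converges for $0<u\leq1$, and its expansion by order is its asymptotic expansion as $u\to0$.
\end{proposition}
\pf A term of degree $n$ in $q$ is a product of $Nn$ factors (\ref{pair}). In each of them $w=a_{ij}+w_0$, where $w_0$ is a real weight from (\ref{armleg}). Put $\eta=\min(\e_1,-\e_2)$. If $i=j$, then $|w_0|$ and $|w_0-\e|$ are at least $\eta$. If $i\neq j$, then $|{\rm Im}\,w|\geq|b_j-b_i|$. In both cases the factor is at most $1+C/(1+w_0^2)$ in absolute value, uniformly in $u$.

In either sum in (\ref{armleg}), $w_0$ is monotone along every row and every column, with steps at least $\eta$. A diagram with at most $n$ boxes is covered by $\sqrt n$ rows and $\sqrt n$ columns. Hence the product of our bounds is $e^{O(\sqrt n)}$.

Each factor is smooth in $u\in[0,1]$, and its $r$--th derivative is $O(n^r)$. The number of terms of degree $n$ is $e^{O(\sqrt n)}$. So the series may be differentiated termwise on $[0,1]$ any number of times. Taylor's theorem at $u=0$ completes the proof. \epf

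\section{Conclusion and further questions}

\begin{itemize}
\item[(a)] The proof used three properties of $Z$: the blow--up formula, the conditions (\ref{sym}), and one explicit value. For other simple groups, where S--duality involves the Langlands dual group, one would first need an instanton sum with the analogous properties.
\item[(b)] Similar predictions exist for the $SU(2)$ theory with four flavors, that is, for four--point Virasoro blocks \cite{HKK}, \cite{B1}. They call for a version of Lemma \ref{A3} with four masses.
\item[(c)] It would be interesting to know whether the same difference equation also controls the exponentially small corrections to the Fourier transform.
\end{itemize}

\section{Appendix}

\subsection{Appendix A}

Here we study the equation $\delta f=g$ in the space $\cS_n$ defined by (\ref{sym}).

\begin{lemma}\label{A1}
If $f\in\cS_n^\circ$, then $\delta f$ and $\e_1^rf^{(1)}+\e_2^rf^{(2)}$, for $r\geq1$, are polynomials.
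\end{lemma}
\pf Let $P=\e_1\e_2f$. Then
$$\e_1^rf^{(1)}+\e_2^rf^{(2)}=\frac{\e_1^{r-1}P^{(1)}-\e_2^{r-1}P^{(2)}}{\e_2-\e_1},\qquad
\e_1\e_2\,\delta f=P-\frac{\e_2P^{(1)}-\e_1P^{(2)}}{\e_2-\e_1}.$$
Since $P$ is symmetric in $\e_1,\e_2$, we have $P^{(1)}=P^{(2)}$ when $\e_1=\e_2$. So both right hand sides are polynomials. The second one vanishes at $\e_1=0$ and at $\e_2=0$. \epf

For the next two lemmas, write a nonzero $f\in\cS_n$ as a polynomial in $\nu=m-\e/2$. By (\ref{sym}) it is even and nonconstant, so its degree $j$ is even and at least $2$. Let $P/\e_1\e_2$ be its leading coefficient. Then $P\in\Q(\e_1,\e_2)$ is symmetric and homogeneous of degree $n+2-j$.

We have $\nu^{(1)}=\nu+\e_1/2$ and $\nu^{(2)}=\nu+\e_2/2$, and $f$ has no term of degree $j-1$. The coefficients $\alpha$ of $\nu^j$ and $\beta$ of $\nu^{j-1}$ in $\delta f$ are therefore given by
$$\e_1\e_2\,\alpha=P-\frac{\e_2P^{(1)}-\e_1P^{(2)}}{\e_2-\e_1},\qquad \beta=-\frac j2\cdot\frac{P^{(1)}-P^{(2)}}{\e_2-\e_1}.$$
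Eliminating $P^{(2)}$, we find
\begin{equation}\label{key}
P(\e_1,\e_2)-P(\e_1,\e_2-\e_1)=\e_1\e_2\,\alpha-\frac{2\e_1}{j}\,\beta .
\end{equation}

\begin{lemma}\label{A2}
If $f\in\cS_n$ and $\delta f$ is a polynomial, then $f\in\cS_n^\circ$.
\end{lemma}
\pf The right hand side of (\ref{key}) is a polynomial. Regard $P$ as a rational function of $\e_2$ over $\Q(\e_1)$. Its set of finite poles is invariant under translation by $\e_1$, so it is empty. By symmetry,
$$P\in\Q(\e_1)[\e_2]\cap\Q(\e_2)[\e_1]=\Q[\e_1,\e_2].$$
Subtract from $f$ the element $P\cdot(\nu^j-(\e/2)^j)/\e_1\e_2$ of $\cS_n^\circ$. By Lemma \ref{A1} the difference again satisfies the hypothesis, and it has smaller degree in $\nu$. We conclude by induction. \epf

\begin{lemma}\label{A3}
Let $n\geq1$ and $f\in\cS_n^\circ$. If $\delta f=0$ and $f^\natural=0$, then $f=0$.
\end{lemma}
\pf Let $f\neq0$ and $\delta f=0$. By (\ref{key}), $P$ is periodic in $\e_2$, hence independent of $\e_2$. By symmetry $P$ is a constant, and so $j=n+2$. It follows that the kernel of $\delta$ on $\cS_n^\circ$ is zero for odd $n$, and at most one--dimensional for even $n$. For even $n$ it contains $\kappa_n$ by (\ref{dk}), and $\kappa_n^\natural=2/n!\neq0$ by (\ref{knat}). \epf

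\subsection{Appendix B}

We derive Theorem \ref{blow} from the Euler characteristics of fibers. Such fiber counts are classical in the study of non--equivariant blow--up formulas \cite{LQ}.

Fix $0\leq d<N$, and let $p$ be the blow--down map. Let $\widehat M(n)$, $n\geq0$, be the moduli spaces entering $\widehat Z_d$, numbered from the smallest discriminant. We use the following facts from \cite[Sections 2 and 3]{NY}.

The points of the Uhlenbeck space $M_0(n)$ are pairs $(\mathcal E,\xi)$, where $\mathcal E$ is a framed vector bundle, $\xi$ is an effective zero--cycle on $\mathbb C^2$, and $c_2(\mathcal E)+\deg\xi=n$. The only fixed point is $o_n=(\mathcal O^N,n[0])$. There are equivariant projective morphisms
$$\pi_n:M(n)\to M_0(n),\qquad \widehat\pi_n:\widehat M(n)\to M_0(n).$$
The first sends $E$ to $E^{\vee\vee}$ and the cycle of $E^{\vee\vee}/E$. The second sends $E$ to $(p_*E)^{\vee\vee}$ and the sum of the cycles of $(p_*E)^{\vee\vee}/p_*E$ and $R^1p_*E$. Let $\iota:M_0(n-1)\to M_0(n)$ be the closed embedding that adds $[0]$ to $\xi$.

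Put $e_n=\chi(\pi_n^{-1}(o_n))$ and $\widehat e_n=\chi(\widehat\pi_n^{-1}(o_n))$. These are the numbers of fixed points in $M(n)$ and $\widehat M(n)$. Define integers $y_j$ by
$$\sum_n\widehat e_nq^n=\sum_jy_jq^j\cdot\sum_ne_nq^n .$$

Let $(\mathcal E,\xi)\in M_0(n)$, and let $r$ be the multiplicity of $0$ in $\xi$. A point of either fiber over $(\mathcal E,\xi)$ consists of independent modifications of $\mathcal E$ over the origin and at the other points of $\xi$. The latter are the same for both fibers. Trivialize $\mathcal E$ on a Zariski neighborhood of $0$. Gluing then puts the modifications over the origin in constructible bijection with $\pi_r^{-1}(o_r)$, respectively with $\widehat\pi_r^{-1}(o_r)$. So the two fibers have Euler characteristics $c\,e_r$ and $c\,\widehat e_r$, where $c$ depends only on $\xi-r[0]$. This gives an identity of constructible functions,
\begin{equation}\label{constr}
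(\widehat\pi_n)_*\mathbf 1=\sum_{j=0}^ny_j\ \iota^j_*(\pi_{n-j})_*\mathbf 1 .
\end{equation}

The equivariant Chern--Schwartz--MacPherson transformation \cite{Oh} is an additive map from invariant constructible functions to equivariant homology. It commutes with proper push--forward, and for smooth $X$ it sends $\mathbf 1_X$ to $c^{\mathbb T}(TX)\cap[X]$. Apply it to (\ref{constr}), and multiply the component of complex dimension $i$ by $(-m)^i$. For smooth $X$ the resulting class restricts to $\prod_w(w-m)$ at a fixed point.

Localization at $o_n$ now shows that $\widehat Z_d$, divided by its lowest power of $q$, equals $Z\sum_jy_jq^j$. Hence $\widehat Z_d/Z$ depends only on $q$. Setting $m=0$ gives the value stated in Theorem \ref{blow}. \epf

\end{document}
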